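```latex
\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{La}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title{The heat equation on the sphere and the exact cost\\
of fast observation from a cap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cost of observing or controlling the heat equation from an open set in a
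short time $T$ grows exponentially in $1/T$. We determine the exact rate for
every geodesic ball in every round sphere $S^n$, $n\ge2$. For a ball of radius
$r$ the cost is $\exp((K(r)+o(1))/T)$, where
$K(r)=\Gamma(1/4)^4(\pi-r)^2/(8\pi^3)$ above a critical radius
$r_*\approx0.056$, and $K(r)=\frac14(\frac\pi2+\log\cot\frac r2)^2$ below it.
\end{abstract}

\section{Introduction}

Let $X$ be a compact connected Riemannian manifold and $\omega\subset X$ a
nonempty open set. By the theorems of Lebeau and Robbiano \cite{LR95} and of
Fursikov and Imanuvilov \cite{FI96}, for each $T>0$ there is a smallest finite
constant $\cC_T(\omega)$ such that
\begin{equation}\label{obs}
\|e^{T\Delta}u_0\|_{L^2(X)}\le \cC_T(\omega)\,
\|e^{t\Delta}u_0\|_{L^2((0,T)\times\omega)}\qquad(u_0\in L^2(X)).
\end{equation}
By duality, this is also the cost of steering an initial temperature of norm
one to zero in time $T$ with a control supported in $\omega$. It is a
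long-standing problem, put in geometric form by Miller \cite{Mi04}, to find
the limit of $T\log\cC_T(\omega)$ as $T\to0$.

Miller proved the lower bound $d^2/4$, where $d$ is the largest distance of a
point from $\omega$. He also gave an upper bound under the geometric control
condition, which requires that every geodesic meets $\omega$. For an interval
of length $d$ observed at one end, the lower bound was raised to $d^2/2$ by
Lissy \cite{Li15}. The upper bound was lowered to $3d^2/4$ by Tenenbaum and
Tucsnak \cite{TT07} and to about $0.6966\,d^2$ by Dard\'e and Ervedoza
\cite{DE19}. The last value is reported to be optimal in \cite{Li26}. We quote
that preprint from memory and do not use it, and we claim no novelty for the
interval. Related sharp estimates in infinite time are due to Ervedoza and
Zuazua \cite{EZ11}.

Much less is known when the geometric control condition fails. The basic
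example is a cap $\omega_r$ of radius $r\le\pi/2$ in the unit sphere. Laurent
and L\'eautaud \cite{LL21} used it to disprove Miller's conjecture that the
rate is governed by $d$. They showed that the rate lies between two constant
multiples of $\log^2r$ for small $r$. Their lower bound comes from spherical
harmonics which concentrate on the equator, and these yield
$\frac14\log^2\sin r$. To our knowledge, neither the value of the limit nor its
existence has been established for any such cap.

In this paper we solve the problem for all caps in all spheres $S^n$, $n\ge2$.
The limit exists, does not depend on $n$, and is given by
\begin{equation}\label{K}
K(r)=\begin{cases}
\dfrac14\Big(\dfrac\pi2+\log\cot\dfrac r2\Big)^2&\text{for }0<r\le r_*,\\[3mm]
\dfrac{\Gamma(1/4)^4}{8\pi^3}\,(\pi-r)^2&\text{for }r_*\le r<\pi.
\end{cases}
\end{equation}
Here $r_*\approx0.056$ is the unique radius in $(0,\pi/2)$ at which the two
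expressions agree. Thus the loss of geometric control at $r=\pi/2$ does not
affect the rate until the cap has become very small. Moreover, the bound
obtained from equatorial eigenfunctions is never attained, although it has the
correct leading term as $r\to0$. We do not treat general manifolds.

The proof rests on the moment method of Fattorini and Russell
\cite{FR71,FR74}. All angular momenta have to be treated at once and without
any exponential loss, because for $r<r_*$ the rate is attained at angular
momenta of order $1/T$.

Section \ref{sec_fund} reduces the question to a family of moment problems.
Section \ref{sec_bio} contains two-sided bounds for biorthogonal functions,
which are evaluated for the sphere in Section \ref{sec_rad}. This leads to an
extremal problem in three variables. We solve it in Section \ref{sec_main} and
deduce \eqref{K}.

\section{Fundamentals of observation from a cap}\label{sec_fund}

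Fix $n\ge2$. Let $\theta\in[0,\pi]$ be the distance from a fixed point of
$S^n$. For $R\in(0,\pi)$ we put $r=\pi-R$ and
\[
\Omega_R:=\{\theta<R\},\qquad \omega_r:=\{\theta>R\}.
\]
Throughout, $0<T\le1$ and $0<\eps<1$. Constants $C$ may depend on $n$ and on
the radii, and constants $C_\eps$ also on $\eps$.

\begin{Def}
We denote by $\cB_T(R)\in(0,\infty]$ the smallest constant such that
\[
\|w(T)\|_{L^2(\Omega_R)}\le\cB_T(R)\,
\|\partial_\theta w\|_{L^2((0,T)\times\partial\Omega_R)}
\]
for all solutions $w$ of the Dirichlet heat equation on $\Omega_R$ with
$w(0)\in H^1_0(\Omega_R)$.
\end{Def}

The following comparison of interior and boundary observation is of a standard
kind.

\begin{La}\label{transfer}
Let $R<R'<\pi$. Then
\[
\cB_T(R)\le C\big(1+\cC_T(\omega_r)\big),\qquad
\cC_T(\omega_r)\le C_\eps T^{-1/2}\big(1+\cB_{(1-\eps)T}(R')\big).
\]
\end{La}

\begin{proof}
Extend a Dirichlet solution $w$ by zero. It then solves the heat equation on
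$S^n$ with a source carried by $\partial\Omega_R$, whose density is
$\partial_\theta w$. By the trace theorem this source belongs to
$L^2(0,T;H^{-1}(S^n))$. For $u=e^{t\Delta}w(0)$ the energy estimate gives
\[
\sup_{t\le T}\|u(t)-w(t)\|_{L^2(S^n)}\le
C\|\partial_\theta w\|_{L^2((0,T)\times\partial\Omega_R)}.
\]
Since $w=0$ on $\omega_r$, the first inequality follows from \eqref{obs}.

Now let $u$ be any solution on $S^n$, and write $\mathcal O$ for its norm in
$L^2((0,T)\times\omega_r)$. Choose $\chi\in C_c^\infty(\Omega_{R'})$ equal to
$1$ near $\overline{\Omega_R}$. The support $E$ of $1-\chi$ is a compact subset
of $\omega_r$, so the local energy inequality yields
\[
\|u(T)\|_{L^2(E)}+\|u\|_{L^2(\eps T,T;H^1(E))}\le C_\eps T^{-1/2}\mathcal O.
\]
On $(\eps T,T)\times\Omega_{R'}$ write $\chi u=w+w_1$, where $w$ is the
Dirichlet solution with $w(\eps T)=\chi u(\eps T)$. Then $w_1$ has zero initial
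and boundary values and the source $-[\Delta,\chi]u$, which is supported in
$E$. By maximal $L^2$-regularity, the $L^2$-norms of $w_1(T)$ and of
$\partial_\theta w_1$ on the lateral boundary are at most
$C_\eps T^{-1/2}\mathcal O$. On that boundary
$\partial_\theta w=-\partial_\theta w_1$. This gives the second inequality.
\end{proof}

We next separate variables. If $Y$ is a spherical harmonic of degree $m$ on
$S^{n-1}$, then $-\Delta$ acts on $(\sin\theta)^{-(n-2)/2}v(\theta)Y$ as
$L_\nu-n(n-2)/4$ acts on $v$, where
\[
L_\nu:=-\partial_\theta^2-\cot\theta\,\partial_\theta+V,\qquad
V=V_\nu(\theta):=\frac{\nu^2}{\sin^2\theta},\qquad \nu=m+\frac{n-2}2 .
\]
The solution of $L_\nu\varphi=z\varphi$ which is regular at $0$ is
\[
\varphi(\theta,z)=\tan^\nu\tfrac\theta2\cdot
{}_2F_1\big(-\ell,\ell+1;\nu+1;\sin^2\tfrac\theta2\big)
=\Gamma(\nu+1)\,\mathsf P_\ell^{-\nu}(\cos\theta),\qquad z=\ell(\ell+1).
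\]
Let $\lambda_1<\lambda_2<\dots$ be the eigenvalues of $L_\nu$ on $(0,R)$ with
the Dirichlet condition at $R$. Their dependence on $\nu$ is suppressed. The
functions $\varphi_k:=\varphi(\cdot,\lambda_k)$ form an orthogonal basis of
$L^2((0,R),\sin\theta\,d\theta)$, whose norm we denote by $\|\cdot\|$. The
variational principle gives
\begin{equation}\label{low}
\lambda_1\ge\nu(\nu+1),\qquad \lambda_1\ge\min_{(0,R]}V,\qquad
\lambda_1\ge\lambda_*>0,
\end{equation}
where $\lambda_*$ is the first eigenvalue for $\nu=0$.

The hypergeometric series shows that $\varphi(R,\cdot)$ is entire of order at
most $1/2$. Hadamard's theorem and Green's formula therefore give
\[
\varphi(R,z)=\tan^\nu\tfrac R2\cdot S(z),\qquad
\|\varphi_k\|^2=\sin R\,|\partial_z\varphi(R,\lambda_k)\,\varphi_k'(R)|,
\]
where
\[
S(z):=\prod_{j\ge1}\Big(1-\frac z{\lambda_j}\Big).
\]
Let $d_k(T)$ be the infimum of the norms of all $q\in L^2(0,T)$ with
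\begin{equation}\label{bio}
\int_0^Tq(t)e^{-\lambda_jt}\,dt=\delta_{jk}\qquad(j\ge1).
\end{equation}
By the Hahn-Banach theorem, it is the best constant in
$|a_k|\le d_k(T)\|\sum_ja_je^{-\lambda_jt}\|_{L^2(0,T)}$ for finite sums. The
cost of recovering the $k$-th normalized Fourier coefficient at time $T$ from
the derivative at $R$ is thus
\begin{equation}\label{ck}
c_{\nu,k}(T):=e^{-\lambda_kT}d_k(T)\frac{\|\varphi_k\|}{|\varphi_k'(R)|}
=\frac{\sin R\,\tan^\nu(R/2)}{\|\varphi_k\|}\;
e^{-\lambda_kT}d_k(T)\,|S'(\lambda_k)|.
\end{equation}
Finite sums of eigenfunctions are dense in $H_0^1(\Omega_R)$, and orthogonal
spherical harmonics contribute orthogonally both in $\Omega_R$ and on its
boundary. The shift $n(n-2)/4$ only causes a bounded factor. Hence
\begin{equation}\label{sandwich}
C^{-1}\sup_{\nu,k}c_{\nu,k}(T)\le\cB_T(R)\le C\sup_\nu\sum_{k\ge1}c_{\nu,k}(T),
\end{equation}
where $\nu$ runs through $\frac{n-2}2+\{0,1,2,\dots\}$.

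\section{Biorthogonal functions}\label{sec_bio}

In this section $0<\lambda_1<\lambda_2<\dots$ is any sequence with
$\sum1/\lambda_j<\infty$, and $S$ and $d_k$ are defined as above. For $b\ge0$
we put
\[
\Lambda_j:=\sqrt{\lambda_j^2+b^2},\qquad
Q_k(T,b):=e^{-T(\lambda_k+\Lambda_k)/2}\prod_{j\ge1}
\frac{\Lambda_j+\Lambda_k}{\lambda_j}.
\]
We shall compare the factor $e^{-\lambda_kT}d_k(T)|S'(\lambda_k)|$ in
\eqref{ck} with $Q_k(T,b)$. For $b=0$, the lower bound is the familiar argument
with a Blaschke product in a half-plane, as in \cite{Li15}.

\begin{Prop}\label{lower}
For all $b\ge0$ and $k\ge1$,
\[
e^{-\lambda_kT}d_k(T)\,|S'(\lambda_k)|\ge\frac{Q_k(T,b)}{2\Lambda_k\sqrt T}.
\]
\end{Prop}

\begin{proof}
By continuity we may assume $b>0$. On $D=\CC\setminus\{iy:|y|\ge b\}$ the
principal root $Z=\sqrt{z^2+b^2}$ is holomorphic and satisfies
$\Re Z\ge|\Re z|$. If $q$ satisfies \eqref{bio}, then
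\[
\Psi(z):=e^{T(z-Z)/2}\int_0^Tq(t)e^{-zt}\,dt
\]
is therefore bounded on $D$ by $\sqrt T\|q\|_{L^2}$. It vanishes at $\lambda_j$
for $j\ne k$. The function $(\lambda_j-z)/(\Lambda_j+Z)$ is holomorphic on $D$,
has its only zero at $\lambda_j$, and its modulus tends to $1$ on the slits and
at infinity. Divide $\Psi$ by finitely many of these functions, apply the
maximum principle, and let their number tend to infinity. We obtain
\[
e^{T(\lambda_k-\Lambda_k)/2}=\Psi(\lambda_k)
\le\sqrt T\|q\|_{L^2}\prod_{j\ne k}\frac{|\lambda_j-\lambda_k|}{\Lambda_j+\Lambda_k}
=\sqrt T\|q\|_{L^2}\,2\Lambda_k|S'(\lambda_k)|
\prod_{j\ge1}\frac{\lambda_j}{\Lambda_j+\Lambda_k}.\qedhere
\]
\end{proof}

For the converse we need a multiplier. It is obtained by discretizing the Riesz
measure of a subharmonic function. This device belongs to the theory of
Beurling and Malliavin (see \cite{Ko92}) and was used in control theory by
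Glass \cite{Gl10}.

\begin{La}\label{mult}
Suppose that $\sum_j1/\Lambda_j\le T/2$, and put
\[
U(Z):=\frac T2\Re Z-\sum_j\log\Big|1+\frac Z{\Lambda_j}\Big|\qquad(\Re Z\ge0).
\]
There is an even entire function $H$ with $|H(Z)|\le e^{T|Z|/2}$ such that for
$x\ge0$ and $y\in\RR$,
\[
e^{-2}(1+Tx)^{-2}e^{U(x)}\le H(x)\le e^{U(x)},\qquad
|H(iy)|\le e^2(1+T|y|)\,e^{U(iy)}.
\]
\end{La}

\begin{proof}
Let $\vartheta(Y)=TY/2-\sum_j\arctan(Y/\Lambda_j)$. By hypothesis
$0<\vartheta'\le T/2$ on $(0,\infty)$, and $\vartheta'\to T/2$ at infinity. So
$Y(s):=\vartheta^{-1}(\pi s)$ is defined for $s\ge0$ and satisfies $Y(0)=0$ and
$|Y(s)-Y(s')|\ge2\pi|s-s'|/T$. For $\Re Z\ge0$ we have the classical integrals
\begin{equation}\label{logint}
\int_0^\infty\log\Big|1+\frac{Z^2}{Y^2}\Big|\,dY=\pi\Re Z,\qquad
\int_0^\infty\log\Big|1+\frac{Z^2}{Y^2}\Big|\frac{\Lambda\,dY}{\Lambda^2+Y^2}
=\pi\log\Big|1+\frac Z\Lambda\Big|.
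\end{equation}
They show that $U(Z)=\int_0^\infty l(s)\,ds$ with $l(s)=\log|1+Z^2/Y(s)^2|$.
Define
\[
H(Z):=\prod_{p\ge1}\big(1+Z^2/Y(p)^2\big).
\]
For $Z=x\ge0$ the function $l$ decreases, whence
$U(x)-\int_0^1l\le\log H(x)\le U(x)$. Here
\[
\int_0^1l(s)\,ds\le\int_0^1\log(1+T^2x^2/s^2)\,ds\le2\log(1+Tx)+2.
\]
It also follows that $|H(Z)|\le H(|Z|)\le e^{T|Z|/2}$.

For $Z=iy\ne0$ let $Y(s_0)=|y|$ and $p_0=\lfloor s_0\rfloor$. Now $l$ decreases
on $(0,s_0)$ and increases on $(s_0,\infty)$. Therefore
$\log|H(iy)|\le U(iy)-\int_{p_0}^{p_0+1}l$. With $\delta=|Y(s)-|y||$ we have
$e^{l(s)}\ge\delta/Y(s)\ge\delta/(\delta+|y|)$. For $|s-s_0|\le1$ this gives
\[
-l(s)\le\log(1+T|y|)-\log|s-s_0|,
\]
and integration completes the proof.
\end{proof}

\begin{Prop}\label{upper}
Let $b=0$ if $\sum1/\lambda_j\le T/2$, and otherwise let $b>0$ be determined by
$\sum1/\Lambda_j=T/2$. Put $T'=(1+2\eps)T$. Then, with an absolute constant $C$,
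\[
e^{-\lambda_kT'}d_k(T')\,|S'(\lambda_k)|\le
\frac{C(1+T\Lambda_k)^2}{\eps\sqrt{\lambda_k}}\,e^{-\eps T\lambda_k}\,Q_k(T,b).
\]
\end{Prop}

\begin{proof}
Again write $Z=\sqrt{z^2+b^2}$. As $H$ is even,
\[
\Phi(z):=\frac{S(z)}{z-\lambda_k}\,H(Z)\,\frac{\sinh(\eps Tz)}{\eps Tz}
\]
is entire. Its exponential type is at most $T'/2$, since $S$ has type zero.

Let $P=\prod_j\Lambda_j/\lambda_j$ and $z=iy$. If $|y|\ge b$, then $Z$ is
imaginary, $|Z|\le|y|$ and $|\lambda_j-z|=|\Lambda_j+Z|$. Thus
$|S(z)|e^{U(Z)}=P$. If $|y|<b$, then $0<Z\le b$ and
$|\lambda_j-z|^2=\Lambda_j^2-Z^2$. In this case
\[
|S(z)|e^{U(Z)}=P\exp\Big(\frac{TZ}2-\sum_j\artanh\frac Z{\Lambda_j}\Big)\le P
\]
by the choice of $b$. Lemma \ref{mult} now gives
$|\Phi(iy)|\le CP/(\eps|iy-\lambda_k|)$, so that
$\|\Phi\|_{L^2(i\RR)}\le CP/(\eps\sqrt{\lambda_k})$.

By the Paley-Wiener theorem, $e^{T'(\lambda_k-z)/2}\Phi(z)/\Phi(\lambda_k)$ is
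the Laplace transform of some $q\in L^2(0,T')$, which satisfies \eqref{bio} on
$(0,T')$. Plancherel's formula and the lower bound for $H(\Lambda_k)$ yield
\[
d_k(T')\,|S'(\lambda_k)|\le\frac{C(1+T\Lambda_k)^2}{\eps\sqrt{\lambda_k}}\,
e^{T'\lambda_k/2}\,Pe^{-U(\Lambda_k)}.
\]
Finally, $Pe^{-U(\Lambda_k)}=e^{T\lambda_k/2}Q_k(T,b)$.
\end{proof}

\section{The radial operators}\label{sec_rad}

We return to the eigenvalues of $L_\nu$ and estimate the product in $Q_k$ and
the norm $\|\varphi_k\|$. All constants are independent of $\nu$, $k$ and $b$.
Put
\[
N(\lambda):=\#\{j:\lambda_j<\lambda\},\qquad
N_0(\lambda):=\frac1\pi\int_0^R\sqrt{(\lambda-V)_+}\,d\theta\le\sqrt\lambda .
\]

\begin{La}\label{weyl}
For all $\nu\ge0$ and $\lambda>0$ we have
$|N(\lambda)-N_0(\lambda)|\le\eps\sqrt\lambda+C_\eps$.
\end{La}

\begin{proof}
By Sturm's oscillation theorem, $N(\lambda)$ is the number of zeros in $(0,R)$
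of $y=\sqrt{\sin\theta}\,\varphi(\theta,\lambda)$. This function satisfies
\[
y''+\Big(\lambda-V+\frac14+\frac1{4\sin^2\theta}\Big)y=0.
\]
We may assume $\eps<R$. Comparison with
$\sqrt\theta J_0(\theta\sqrt{\lambda+1})$ shows that $y$ has at most
$\eps\sqrt\lambda+C$ zeros in $(0,\eps]$. Split $[\eps,R]$ into finitely many
intervals $I$, independent of $\nu$, on each of which $\sin^2\theta$ varies by
a factor of at most $1+\eps^2$. Then $\sqrt{(\lambda-V)_+}$ varies on $I$ by at
most $\eps\sqrt\lambda$. By comparison with equations with constant
coefficients, the number of zeros in $I$ differs from
$\frac1\pi\int_I\sqrt{(\lambda-V)_+}$ by at most
$\eps|I|\sqrt\lambda+C_\eps$. Sum over $I$ and rename $\eps$.
\end{proof}

\begin{Def}
For $0\le\nu\le x$ let
\[
A(\nu,x):=\tfrac12(x+\nu)\log(x+\nu)-\tfrac12(x-\nu)\log(x-\nu)-\nu\log\nu .
\]
For $0\le\nu\le\sqrt\mu$ and $b\ge0$ we put
\[
M:=\sqrt{\mu^2+b^2},\qquad G(\lambda):=\log\frac{M+\sqrt{\lambda^2+b^2}}\lambda,
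\]
\[
F_R(\nu,\mu,b):=\frac1\pi\int_0^R\!\!\int_0^\infty G(\xi^2+V)\,d\xi\,d\theta
+A(\nu,\sqrt\mu)+\nu\log\tan\frac R2 .
\]
\end{Def}

Note that $0\le G(\lambda)\le\log(1+2M/\lambda)$ and
$0\le-G'(\lambda)\le1/\lambda$. In particular $F_R$ is continuous. It is also
homogeneous:
\begin{equation}\label{hom}
F_R(c\nu,c^2\mu,c^2b)=c\,F_R(\nu,\mu,b)\qquad(c>0).
\end{equation}
Moreover, $\partial_xA=\artanh(\nu/x)$ and
\begin{equation}\label{Aint}
A(\nu,x)=\int_0^{\pi/2}\Big(\sqrt V-\sqrt{(V-x^2)_+}\Big)\,d\theta .
\end{equation}
Indeed, both sides equal $\nu\log2$ at $x=\nu$, and they have the same
derivative in $x$.

\begin{La}\label{prod}
For $\mu=\lambda_k$ and all $b\ge0$,
\[
\Big|\sum_j\log\frac{\Lambda_j+\Lambda_k}{\lambda_j}
-\frac1\pi\int_0^R\!\!\int_0^\infty G(\xi^2+V)\,d\xi\,d\theta\Big|
\le\eps\sqrt{\Lambda_k}+C_\eps .
\]
\end{La}

\begin{proof}
Here $M=\Lambda_k$. The two terms are $\int G\,dN=\int N|G'|$ and
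$\int G\,dN_0=\int N_0|G'|$. On $(0,\lambda_*)$ we have $N=0$ and
$N_0|G'|\le\lambda^{-1/2}$. By Lemma \ref{weyl} and \eqref{logint}, the
difference is therefore at most
\[
C+\eps\int_0^\infty G(\xi^2)\,d\xi+C_\eps G(\lambda_*)
\le C+\eps\pi\sqrt{2M}+C_\eps\log(1+2M/\lambda_*).
\]
It remains to rename $\eps$.
\end{proof}

\begin{La}\label{norm}
\begin{enumerate}
\item[\rm(i)] We have
$\log\|\varphi_k\|\ge-A(\nu,\sqrt{\lambda_k})-\eps\sqrt{\lambda_k}-C_\eps$.
\item[\rm(ii)] If $R>\pi/2$ and $\nu\ge c\sqrt{\lambda_k}$ with $c>0$, then
$\log\|\varphi_k\|\le-A(\nu,\sqrt{\lambda_k})+\eps\sqrt{\lambda_k}+C_{\eps,c}$.
\end{enumerate}
\end{La}

\begin{proof}
Write $\lambda=\lambda_k=\ell(\ell+1)$, where $\ell\ge\nu$ by \eqref{low}. We
regard $\varphi=\varphi_k$ as a function on $(0,\pi)$. By
\cite[14.5.1--2]{DLMF} and the reflection formula,
\begin{align*}
|\varphi(\tfrac\pi2)|&=\frac{\Gamma(\nu+1)}{2^\nu\sqrt\pi}\,
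\frac{\Gamma(\frac{\ell-\nu+1}2)}{\Gamma(\frac{\ell+\nu+2}2)}\,
\big|\cos\tfrac{\pi(\ell-\nu)}2\big|,\\
|\varphi'(\tfrac\pi2)|&=\frac{2\Gamma(\nu+1)}{2^\nu\sqrt\pi}\,
\frac{\Gamma(\frac{\ell-\nu+2}2)}{\Gamma(\frac{\ell+\nu+1}2)}\,
\big|\sin\tfrac{\pi(\ell-\nu)}2\big| .
\end{align*}
Since $\ell\le\sqrt\lambda\le\ell+\frac12$, Stirling's formula gives, uniformly
in $\nu$,
\begin{equation}\label{equator}
\log\big(|\varphi|+|\varphi'|\big)(\tfrac\pi2)
=-A(\nu,\sqrt\lambda)+O(\log(2+\lambda)).
\end{equation}

On the interval $I=\{V\le\lambda\}$, which contains $\pi/2$, consider
$E=\varphi'^2+(\lambda-V+\eps^2\lambda)\varphi^2$. We have
\[
E'=-2\cot\theta\,\varphi'^2+2\eps^2\lambda\varphi\varphi'+2V\cot\theta\,\varphi^2,
\]
and hence $|E'|\le(\eps\sqrt\lambda+2\eps^{-2}|\cot\theta|)E$. Together with
\eqref{equator} this shows, after renaming $\eps$, that
\begin{equation}\label{allowed}
\big|\log(|\varphi|+|\varphi'|)(\theta)+A(\nu,\sqrt\lambda)\big|
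\le\eps\sqrt\lambda+C_{\eps,c}\qquad(\theta\in I,\ \sin\theta\ge c).
\end{equation}

(i) The point $\theta_1=\min(R,\pi/2)$ lies in $I$ by \eqref{low}. On
$[\theta_1/2,\theta_1]$ we have $V\le C\lambda$, so the differential equation
bounds the $H^2$-norm of $\varphi$ there by $C\lambda\|\varphi\|$. Thus
$(|\varphi|+|\varphi'|)(\theta_1)\le C\lambda\|\varphi\|$, and \eqref{allowed}
applies.

(ii) Now $\sin\theta\ge c$ on all of $I$. The function $\varphi$ vanishes at
$0$ and at $R$. By the differential equation, $|\varphi|$ has no positive local
maximum where $V>\lambda$. Hence its maximum on $[0,R]$ is attained in $I$, and
\eqref{allowed} applies again.
\end{proof}

\section{The observability constant}\label{sec_main}

The preceding results compare $\log c_{\nu,k}(T)$ with
$F_R(\nu,\lambda_k,b)-T(\lambda_k+\Lambda_k)/2$. In view of \eqref{hom} we are
led to the number
\[
\rho(R):=\max\{F_R(\nu,\mu,b):\ 0\le\nu\le\sqrt\mu,\ b\ge0,\ \mu+M=1\}.
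\]
The normalization $\mu+M=1$ means that $b^2=1-2\mu$. So the maximum is taken
over a compact set, and
\begin{equation}\label{rho}
F_R(\nu,\mu,b)\le\rho(R)\sqrt{\mu+M}
\end{equation}
holds on the whole domain of $F_R$. We shall use the constants
\[
I_0:=\int_0^\infty\frac{d\xi}{\sqrt{1+\xi^4}}=\frac{\Gamma(1/4)^2}{4\sqrt\pi}
=1.8540\ldots,\qquad
\sigma:=\frac1\pi\int_0^\infty\arsinh(\xi^{-2})\,d\xi=\frac{2I_0}\pi=1.1803\ldots
\]
and, for $r<\pi/2$,
\[
\gamma(r):=\frac\pi2+\log\cot\frac r2 .
\]
The two expressions in \eqref{K} are $\gamma(r)^2/4$ and $\sigma^2R^2/2$. They
will arise from the faces $b=0$ and $\nu=0$ respectively. We begin with the
latter.

\begin{La}\label{face1}
We have $F_R(0,0,1)=\sigma R$. Now let $\mu+M=1$. Then
$F_R(\nu,\mu,b)\le\sigma R$ if $\nu=0$ or if $R\le\pi/2$. Moreover,
$R\mapsto F_R(\nu,\mu,b)$ is convex on $[\pi/2,\pi)$.
\end{La}

\begin{proof}
The first assertion is the definition of $\sigma$. For $v\ge0$ put
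\[
g(v):=\sqrt v+\frac1\pi\int_0^\infty G(\xi^2+v)\,d\xi
=\frac1\pi\int_0^\infty\log\frac{M+\sqrt{(\xi^2+v)^2+b^2}}{\xi^2}\,d\xi,
\]
where we used \eqref{logint}. The function $g$ is increasing. Since $M=1-\mu$,
\[
(\xi^2+\mu)^2+b^2=\xi^4+2\mu\xi^2+M^2\le\big(\sqrt{\xi^4+1}+\mu\big)^2,
\]
and therefore $g(\mu)\le\sigma$. For $v\ge\mu$,
\[
g(v)-\sqrt{v-\mu}=\frac1\pi\int_0^\infty
\log\frac{M+\sqrt{\lambda^2+b^2}}{\lambda-\mu}\Big|_{\lambda=\xi^2+v}\,d\xi,
\]
and the integrand decreases in $\lambda$. Consequently
\begin{equation}\label{gbound}
g(v)-\sqrt{(v-\mu)_+}\le\sigma\qquad(v\ge0).
\end{equation}
By \eqref{Aint} and the identity $\nu\log\tan\frac R2=\int_{\pi/2}^R\sqrt V$,
\[
F_R(\nu,\mu,b)=\int_0^R\Big(g(V)-\sqrt{(V-\mu)_+}\Big)d\theta
+\int_{\pi/2}^R\sqrt{(V-\mu)_+}\,d\theta .
\]
The last integral is nonpositive if $\nu=0$ or $R\le\pi/2$, so \eqref{gbound}
gives the bound. Finally $\partial_RF_R=g(V(R))$, which increases on
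$[\pi/2,\pi)$.
\end{proof}

\begin{La}\label{face2}
Let $R>\pi/2$. Then $F_R(\nu,\mu,0)\le\gamma(r)\sqrt\mu$, with equality for
$\nu=\sqrt\mu\cos r$.
\end{La}

\begin{proof}
By \eqref{logint},
\[
f(s,x):=F_R(s,x^2,0)=\int_0^R\Big(\sqrt{x^2+\frac{s^2}{\sin^2\theta}}
-\frac s{\sin\theta}\Big)d\theta+A(s,x)+s\log\tan\frac R2 .
\]
Let $x=1$ and $0<s<1$. The $s$-derivative of the integrand has the primitive
\[
-\arsinh\frac{s\cot\theta}{\sqrt{1+s^2}}-\log\tan\frac\theta2,
\]
which tends to $-\log(s/\sqrt{1+s^2})$ as $\theta\to0$. Also
$\partial_sA(s,1)=\log(\sqrt{1-s^2}/s)$. Hence
\[
\partial_sf(s,1)=\arsinh\frac{s\cot r}{\sqrt{1+s^2}}-\frac12\log\frac{1+s^2}{1-s^2}
=\arsinh\frac{s\cot r}{\sqrt{1+s^2}}-\arsinh\frac{s^2}{\sqrt{1-s^4}}.
\]
This has the sign of $\cot r-s/\sqrt{1-s^2}$, so $f(\cdot,1)$ is maximal at
$s=\cos r$. At this point Euler's relation gives
\begin{align*}
f(s,1)=\partial_xf(s,1)
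&=\int_0^R\frac{\sin\theta\,d\theta}{\sqrt{\sin^2\theta+s^2}}+\artanh s\\
&=\arcsin\frac1{\sqrt{1+s^2}}+\arcsin\frac s{\sqrt{1+s^2}}+\artanh s=\gamma(r).
\qedhere
\end{align*}
\end{proof}

To exclude maxima outside these two faces we need an elementary estimate. For
$a\ge0$ and $b>0$ let
\[
J(a,b):=\int_a^\infty\frac{d\ell}{\sqrt{\ell^4+b^2}}
\le\frac{I_0}{\sqrt b}-\frac a{\sqrt{a^4+b^2}} .
\]

\begin{La}\label{theta}
Let $R\ge3$, $0<\mu<1/2$, $b^2=1-2\mu$ and
$\nu\ge\nu_0:=\sqrt\mu\tanh(3.5\sqrt\mu)$. Then
\[
\Theta:=\frac1\pi\int_0^R\!\!\int_0^\infty
\frac{d\xi\,d\theta}{\sqrt{(\xi^2+V)^2+b^2}}\le\frac{I_0R}\pi=\frac{\sigma R}2 .
\]
\end{La}

\begin{proof}
We have $\Theta=\int(\lambda^2+b^2)^{-1/2}dN_0(\lambda)$. From
$\int_0^{\pi/2}\sqrt{(\ell^2-V)_+}\,d\theta=\frac\pi2(\ell-\nu)_+$ we get
$N_0(\ell^2)\le(\ell-\nu)_+$. For $\ell\ge\nu$ we also get
\[
N_0(\ell^2)\le\frac{\ell-\nu}2+\Big(\frac R\pi-\frac12\Big)\ell
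\le\frac R\pi\Big(\ell-\frac\nu2\Big).
\]
Integration by parts now shows that
\[
\Theta\le\min\Big\{J(\nu_0,b),\ \frac R\pi J(\nu_0/2,b)\Big\}.
\]

Suppose first that $\mu\le1/8$. Since $\tanh$ is concave and
$\tanh(3.5/\sqrt8)>0.844$, we have $\nu_0/2\ge a:=1.19\mu$. Further
$a^4+b^2\le1$. By convexity and $(4/3)^{1/4}<1.075$ we have
$b^{-1/2}\le1+0.6\mu$. Hence
\[
J(\nu_0/2,b)\le I_0(1+0.6\mu)-1.19\mu\le I_0 .
\]

Now let $\mu\ge1/8$ and put $j(\mu)=J(\sqrt\mu,\sqrt{1-2\mu})$. The homogeneity
relation $a\,\partial_aJ+2b\,\partial_bJ=-J$ gives
$j'=(j-\mu^{-1/2})/(2b^2)$. This is negative because $J(a,b)<1/a$. Thus
\[
j(\mu)\le j(1/8)\le I_0(4/3)^{1/4}-\sqrt8/7<1.59 .
\]
Next, $\sqrt\mu-\nu_0\le2\sqrt\mu\,e^{-7\sqrt\mu}<0.06$, since the middle
expression decreases for $\mu\ge1/8$. From $\nu_0\ge0.84\sqrt\mu$ we obtain
$\nu_0^4+b^2\ge0.49\mu^2+1-2\mu\ge0.35^2$. Therefore
\[
J(\nu_0,b)\le j(\mu)+\frac{\sqrt\mu-\nu_0}{\sqrt{\nu_0^4+b^2}}
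<1.59+0.172<1.77<\frac{3I_0}\pi.\qedhere
\]
\end{proof}

\begin{Prop}\label{extremal}
We have $\rho(R)=\sigma R$ for $R\le\pi/2$, and
$\rho(R)=\max\{\sigma R,\gamma(r)/\sqrt2\}$ for $R>\pi/2$.
\end{Prop}

\begin{proof}
Lemmas \ref{face1} and \ref{face2} settle the case $R\le\pi/2$ and give the
lower bound for $R>\pi/2$. (If $b=0$, then $\mu+M=1$ means $\mu=1/2$.)

Let $R\ge3$ and suppose that $\rho=\rho(R)$ exceeds the asserted value. By the
same lemmas, a maximizer $(\nu,\mu,b)$ has $\nu>0$ and $b>0$. By \eqref{rho} it
is also a maximum point of $F_R-\rho\sqrt{\mu+M}$ on the whole domain of $F_R$.
Since
\[
\partial_bG(\lambda)=\frac b{M\sqrt{\lambda^2+b^2}},
\]
the vanishing of the $b$-derivative means that $\Theta=\rho/2$.

We claim that $\nu\ge\sqrt\mu\tanh(\rho\sqrt\mu)$. This is clear if
$\nu=\sqrt\mu$. Otherwise the $\mu$-derivative vanishes as well. As
$\partial_\mu G(\lambda)\le\frac\mu M(\lambda^2+b^2)^{-1/2}$, we obtain
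\[
\frac\rho2\Big(1+\frac\mu M\Big)=\partial_\mu F_R
\le\frac\mu M\,\Theta+\frac{\artanh(\nu/\sqrt\mu)}{2\sqrt\mu},
\]
and the claim follows from $\Theta=\rho/2$. Because $\rho>3\sigma>3.5$, Lemma
\ref{theta} applies. It gives $\rho=2\Theta\le\sigma R$, a contradiction.

For $R=3$ we have $\gamma(r)=\frac\pi2+\log\tan\frac32<4.3<3\sqrt2\,\sigma$, so
$\rho(3)=3\sigma$. By Lemma \ref{face1} the function $\rho$ is convex on
$[\pi/2,3]$ and $\rho(\pi/2)=\sigma\pi/2$. Hence $\rho(R)\le\sigma R$ on this
interval.
\end{proof}

\begin{Rem}
The function $\gamma(r)-\sqrt2\,\sigma(\pi-r)$ is convex on $(0,\pi/2)$. It
tends to $+\infty$ at $0$ and is negative near $\pi/2$, so it has exactly one
zero $r_*$. Proposition \ref{extremal} therefore says that $\rho(R)^2/2$ is the
function $K(r)$ of \eqref{K}.
\end{Rem}

We arrive at the main result.

\begin{Thm}
Let $n\ge2$, $0<r<\pi$, and let $K$ be given by \eqref{K}. Then the cost of
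observing the heat equation on $S^n$ from a geodesic ball $\omega_r$ of radius
$r$ satisfies
\[
\lim_{T\to0}T\log\cC_T(\omega_r)=K(r).
\]
The same limit holds for the boundary cost $\cB_T(\pi-r)$.
\end{Thm}

\begin{proof}
By Lemma \ref{transfer} and the continuity of $K$, it suffices to treat
$\cB_T(R)$. Write $\rho=\rho(R)$.

\emph{Upper bound.} Fix $\nu$, and let $b$ and $T'=(1+2\eps)T$ be as in
Proposition \ref{upper}. Insert that proposition, Lemma \ref{prod} and Lemma
\ref{norm}\,(i) into \eqref{ck}. Using $\lambda_k\ge\lambda_*$ and
$(1+T\Lambda_k)^2\le C_\eps e^{\eps\sqrt{\Lambda_k}}$, we find
\[
c_{\nu,k}(T')\le C_\eps e^{-\eps T\lambda_k}\exp\Big(F_R(\nu,\lambda_k,b)
+3\eps\sqrt{\Lambda_k}-\frac T2(\lambda_k+\Lambda_k)\Big).
\]
By \eqref{rho}, the argument of $\exp$ is at most
\[
\max_{u\ge0}\Big((\rho+3\eps)\sqrt u-\frac{Tu}2\Big)=\frac{(\rho+3\eps)^2}{2T}.
\]
Lemma \ref{weyl} gives $\sum_ke^{-\eps T\lambda_k}\le C_\eps T^{-1/2}$,
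uniformly in $\nu$. So \eqref{sandwich} implies
\[
\limsup_{T'\to0}T'\log\cB_{T'}(R)\le\tfrac12(1+2\eps)(\rho+3\eps)^2 .
\]
As $\eps\to0$, the right side tends to $\rho^2/2=K(r)$.

\emph{Lower bound from radial solutions.} Take $\nu=(n-2)/2$, $k=1$ and
$b=(\sigma R/T)^2$. Then $\lambda_1$ and $\|\varphi_1\|$ do not depend on $T$.
Proposition \ref{lower}, Lemma \ref{prod} and \eqref{hom} give
\[
T\log c_{\nu,1}(T)\ge F_R(T\nu,T^2\lambda_1,\sigma^2R^2)-\tfrac12\sigma^2R^2-o(1).
\]
The right side tends to $\sigma^2R^2/2$, since $F_R$ is continuous and
$F_R(0,0,\sigma^2R^2)=\sigma^2R^2$.

\emph{Lower bound from large angular momenta.} Let $r<\pi/2$ and
$x=\gamma(r)/(2T)$. For small $T$ choose $\nu\in\frac{n-2}2+\{0,1,2,\dots\}$
with $|\nu-x\cos r|\le1$, and let $\lambda_k$ be the smallest eigenvalue of
$L_\nu$ which is at least $x^2$. The function $N_0(\ell^2)$ is continuous and
homogeneous of degree one in $(\nu,\ell)$, and strictly increasing in
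$\ell\ge\nu$. By Lemma \ref{weyl} it follows that $\lambda_k/x^2\to1$. We apply
Proposition \ref{lower} with $b=0$, together with Lemmas \ref{prod},
\ref{norm}\,(ii) and \ref{face2}, and obtain
\[
T\log c_{\nu,k}(T)\ge F_R(T\nu,T^2\lambda_k,0)-T^2\lambda_k-o(1)
\longrightarrow\frac{\gamma(r)^2}2-\frac{\gamma(r)^2}4=\frac{\gamma(r)^2}4 .
\]
By \eqref{sandwich} and Proposition \ref{extremal}, the two lower bounds show
that $\liminf_{T\to0}T\log\cB_T(R)\ge K(r)$.
\end{proof}

\begin{thebibliography}{99}\itemsep=-2pt
\bibitem{DE19} J. Dard\'e, S. Ervedoza, \textit{On the cost of observability in
small times for the one-dimensional heat equation}, Anal. PDE 12 (2019),
1455--1488.
\bibitem{EZ11} S. Ervedoza, E. Zuazua, \textit{Sharp observability estimates
for heat equations}, Arch. Ration. Mech. Anal. 202 (2011), 975--1017.
\bibitem{FR71} H.O. Fattorini, D.L. Russell, \textit{Exact controllability
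theorems for linear parabolic equations in one space dimension}, Arch. Ration.
Mech. Anal. 43 (1971), 272--292.
\bibitem{FR74} H.O. Fattorini, D.L. Russell, \textit{Uniform bounds on
biorthogonal functions for real exponentials with an application to the control
theory of parabolic equations}, Quart. Appl. Math. 32 (1974), 45--69.
\bibitem{FI96} A.V. Fursikov, O.Yu. Imanuvilov, \textit{Controllability of
Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.
\bibitem{Gl10} O. Glass, \textit{A complex-analytic approach to the problem of
uniform controllability of a transport equation in the vanishing viscosity
limit}, J. Funct. Anal. 258 (2010), 852--868.
\bibitem{Ko92} P. Koosis, \textit{The Logarithmic Integral II}, Cambridge
University Press, 1992.
\bibitem{LL21} C. Laurent, M. L\'eautaud, \textit{Observability of the heat
equation, geometric constants in control theory, and a conjecture of Luc
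Miller}, Anal. PDE 14 (2021), 355--423.
\bibitem{LR95} G. Lebeau, L. Robbiano, \textit{Contr\^ole exact de
l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995),
335--356.
\bibitem{Li15} P. Lissy, \textit{Explicit lower bounds for the cost of fast
controls for some 1-D parabolic or dispersive equations, and a new lower bound
concerning the uniform controllability of the 1-D transport-diffusion
equation}, J. Differential Equations 259 (2015), 5331--5352.
\bibitem{Li26} P. Lissy, \textit{Optimal cost of fast boundary controls for the
one-dimensional heat equation}, preprint,
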